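\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{theo}{Theorem}
\newtheorem{defini}{Definition}
\newtheorem{proposi}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{exam}{Example}

\newcommand{\RM}{{\mathbb R}}
\newcommand{\ZM}{{\mathbb Z}}
\newcommand{\TM}{{\mathbb T}}
\newcommand{\EM}{{\mathbb E}}
\newcommand{\PM}{{\mathbb P}}
\newcommand{\Cc}{{\mathcal C}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Av}{\operatorname{Av}}
\newenvironment{pf}{\par\noindent{\bf Proof: }}{\hfill$\Box$\par\vspace{.2cm}}

\begin{document}

\title{The density of states of stationary Schr\"odinger operators on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compactly supported probability measure is shown to be the density of states of a stationary Schr\"odinger operator $\kappa A+V$ on the Bethe lattice, for some $\kappa>0$, if and only if it is H\"older continuous. No independence or mixing is required of the potential. For $\kappa=1$ and $|V|\leq M$ the best general H\"older exponent is of order $1/\log M$. The bound previously available in this generality was logarithmic. As a consequence, the sets occurring as spectra of ergodic operators are characterized by their local Hausdorff dimension. The H\"older estimate extends to nonamenable unimodular trees of bounded degree, away from an explicit set of energies.
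\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\noindent How singular can the density of states of a Schr\"odinger operator on a regular tree be, if its potential is only known to be bounded and stationary? This paper answers the question by determining all measures that occur.

\vspace{.1cm}

\noindent On Euclidean lattices the general modulus of continuity is $1/\log(1/\epsilon)$, by a theorem of Craig and Simon \cite{CS83}, and on $\ZM$ it cannot be improved \cite{Cr83,GK11}. On the Bethe lattice, the classical results require independent potentials with a regular distribution \cite{We81,AK92}. For a general distribution, Hislop and Marx \cite{HM20} recorded even the continuity of the integrated density of states as an open problem. Atoms on trees were analyzed by Aomoto \cite{Ao91} for periodic operators, and by Bordenave, Sen and Vir\'ag \cite{BSV17} and Salez \cite{Sa20} for unimodular trees. Recently Bordenave \cite{Bo26} extended the Craig--Simon bound to a class of Cayley graphs containing the regular trees of even degree, and raised the problem of exploiting richer structures, such as that of a free group. It will be seen that branching always improves the logarithm to a power, and that this is the only constraint.

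\subsection{An Example: Dilute Impurities}

\noindent Let a potential on $\ZM$ be equal to $1$ on $p\ZM$ and to $0$ elsewhere. Each impurity binds a state, and these states form a band of mass $1/p$ whose width is exponentially small in $p$. This is where the logarithm comes from. On a tree of degree at least $3$, a typical impurity in a set of density $1/p$ lies within distance $O(\log p)$ of another one. This suggests a band width which is at least a power of $1/p$.

\vspace{.1cm}

\noindent Such a heuristic ignores destructive interference, which can defeat it completely. For instance, the adjacency operator of the tree whose degrees alternate between $3$ and $4$ has an eigenvalue of mass $1/7$ at the origin. Even on a regular tree, the logarithm reappears when the hopping amplitudes vary in a compact subset of $(0,\infty)$ (Example~\ref{ex-hop}). A proof must therefore use more than exponential growth.

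\subsection{Main Results}

\noindent The framework is that of unimodular networks \cite{AL07}. It is given by the following assumptions, in which $\Delta\geq 3$, $a_0>0$ and $M$ are constants.

\begin{itemize}
\item[T1)] $(T,o)$ is a random rooted tree with degrees at most $\Delta$.
\item[T2)] Its edges carry weights $a_{xy}=a_{yx}\in[a_0,1]$ and its vertices carry a potential $V(x)\in[-M,M]$.
\item[T3)] The {\em mass transport principle} holds: $\EM\sum_x f(o,x)=\EM\sum_x f(x,o)$ for every nonnegative measurable function $f$ of the isomorphism class of the marked tree with two roots.
\end{itemize}

\noindent The associated operator on $\ell^2(T)$ and its {\em density of states} are
$$H\psi(x)=\sum_{y\sim x}a_{xy}\psi(y)+V(x)\psi(x)\,,
\hspace{1.5cm}
N(I)=\EM\,\langle\delta_o,1_I(H)\delta_o\rangle\,.$$
The Bethe lattice $\TM_d$ is the regular tree of degree $d\geq3$, and $A$ denotes its adjacency operator. The density of states of $\kappa A+V$ is defined by the same formula for every $\kappa>0$.

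\begin{defini}
A random potential on $\TM_d$ is called stationary if [T1-T3] hold with $a\equiv1$ and some $M$. It is called ergodic if, in addition, the events not depending on the root have probability $0$ or $1$. A measure $\nu$ on $\RM$ is called $\alpha$-H\"older if $\nu(I)\leq C|I|^\alpha$ for some $C$ and all intervals $I$.
\end{defini}

\noindent A bounded potential is stationary whenever its law is invariant under all automorphisms of $\TM_d$, or under a group of automorphisms acting freely and transitively on the vertices. Periodic potentials, namely lifts from a finite $d$-regular graph with a uniform root, are stationary too. The central result is the following.

\begin{theo}
\label{th-char}
Let $d\geq3$. For a compactly supported probability measure $\nu$ on $\RM$, the following are equivalent:

(i) $\nu$ is the density of states of $\kappa A+V$ on $\TM_d$, for some $\kappa>0$ and some stationary $V$,

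(ii) $\nu$ is $\alpha$-H\"older for some $\alpha>0$,

(iii) for every small enough $\kappa>0$ there is an ergodic $V$ such that $\kappa A+V$ has density of states $\nu$.
\end{theo}

\noindent Both directions are quantitative. The first one is uniform in the law of the potential and in the energy.

\begin{theo}
\label{th-hold}
For each $d\geq 3$ there is $c_d>0$ such that the density of states of $A+V$, for any stationary $V$ with $|V|\leq M$, satisfies
$$N(I)\leq C(d,M)\,|I|^{\alpha}\,,\hspace{1.5cm}\alpha=\frac{c_d}{\log(2+M)}\,,$$
for all intervals $I$.
\end{theo}

\noindent For the converse, the eigenvalues are prescribed and the potential is treated as the unknown. This idea is due to Craig \cite{Cr83} and P\"oschel \cite{Po83}, who carried it out on Euclidean lattices by a KAM iteration. Their conditions on small divisors cannot hold on $\TM_d$, because exponential growth forces exponentially small divisors. Here the iteration is replaced by an exact formula for the eigenvectors.

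\begin{theo}
\label{th-inv}
Let $\nu$ be a probability measure on $[0,1]$ with $\nu(I)\leq C_0|I|^\beta$ for all intervals $I$, where $\beta>0$. Set $L=(10^4d^4C_0)^{1/\beta}$ and let $0<\kappa\leq(16dL^2)^{-1}$. Then there is an ergodic potential $V:\TM_d\to[0,1]$, with automorphism invariant law, such that $\kappa A+V$ has density of states $\nu$. Almost surely this operator has an orthonormal basis of eigenvectors $(\psi_x)_{x\in\TM_d}$ with $|\psi_x(y)|\leq(4dL)^{-\dist(x,y)}$.
\end{theo}

\noindent In particular the density of states may be purely singular continuous. The possible spectra and the best exponent follow from these two theorems.

\begin{theo}
\label{th-spec}
Let $d\geq3$.
\begin{itemize}
\item[(i)] A nonempty compact set $\Sigma\subset\RM$ is the almost sure spectrum of $\kappa A+V$, for some $\kappa>0$ and some ergodic $V$, if and only if $\inf_U\dim_H(\Sigma\cap U)>0$, where $U$ runs over the open intervals meeting $\Sigma$.
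\item[(ii)] Let $\alpha_d(M)$ be the supremum of all $\alpha$ such that $A+V$ has an $\alpha$-H\"older density of states for every stationary $V$ with $|V|\leq M$. For $M\geq2$, the product $\alpha_d(M)\log M$ stays between two positive constants depending only on $d$.
\end{itemize}
\end{theo}

\begin{rem}
{\em Let $V$ be lifted from a graph with $p$ vertices. By gap labeling (see \cite{Su92,ABS20}) every band has mass at least $1/p$. Hence, by Theorem~\ref{th-hold}, {\em every} band has width at least $(Cp)^{-1/\alpha}$.}
\hfill$\Box$
\end{rem}

\noindent On more general trees some energies must be excluded. For a finite set $S$ of vertices, let $\partial S$ be the set of edges with exactly one endpoint in $S$, and let $H_S$ be the compression of $H$ to $\ell^2(S)$.

\begin{defini}
A finite subtree $D$ is called thin if $|\partial D|\leq\Delta$.
\end{defini}

\begin{theo}
\label{th-gen}
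Let [T1-T3] hold and let $h>0$, $0<\gamma\leq1$, $E\in\RM$. Assume that, almost surely, $|\partial S|\geq h|S|$ for all finite $S$, and $\dist(E,\sigma(H_D))\geq\gamma$ for all thin $D$. Then, for all $\epsilon>0$,
$$N([E-\epsilon,E+\epsilon])\leq C\,\epsilon^{\,c/\log K}\,,
\hspace{1cm}
K=\max\Big\{\frac{2M+2\Delta+2}{a_0}\,,\,\frac{2\Delta}{\gamma}\Big\}\,.$$
Here $c>0$ depends only on $\Delta,h$, while $C$ depends also on $M,a_0,\gamma$.
\end{theo}

\noindent Thin subtrees have at most $\Delta/h$ vertices. So, for the adjacency operator, $N$ is locally H\"older outside the finite set of eigenvalues of the trees of at most this size. Salez \cite{Sa20} proved that there are no atoms outside this set. The clusters used below are an approximate version of his decomposition of an eigenspace.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{H\"older Estimates}

\noindent Theorems~\ref{th-hold} and~\ref{th-gen} are proved together. Their settings are called the {\em regular case} and the {\em nonresonant case}. In the regular case we put $\Delta=d$, $h=d-2$ and $a_0=\gamma=1$, so that $K=2M+2d+2$, and nothing is assumed about $E$.

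\vspace{.1cm}

\noindent The states in a short energy window will turn out to have essentially one degree of freedom on each of certain finite clusters. The vertices between clusters impose linear constraints on these degrees of freedom. The matrix of the constraints is supported on a forest, so its singular values are governed by a recursion without cancellations. The constraints can then be counted against the clusters with only a power loss.

\subsection{The Clusters of a Spectral Window}

\noindent By enlarging $C$, it is enough to consider $\epsilon\leq\min\{\gamma/2,(a_0/12)^5\}$. Since $\|H\|\leq M+\Delta$, it can also be assumed that $|E|\leq M+\Delta+1$. All Hilbert spaces are real. Let
$$P=1_{[E-\epsilon,E+\epsilon]}(H)\,,\qquad v_x=P\delta_x\,,\qquad r_x=\|v_x\|\leq 1\,,\qquad\rho=\epsilon^{1/5}\,.$$
The quantity to be estimated is $\EM\,r_o^2$. Since $P$ commutes with $H$,
\begin{equation}
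\label{eq-eig}
\Big\|(V(y)-E)v_y+\sum_{x\sim y}a_{xy}v_x\Big\|=\|(H-E)v_y\|\leq\epsilon\, r_y\,,
\end{equation}
and therefore
\begin{equation}
\label{eq-star}
\Big\|\sum_{x\sim y}a_{xy}v_x\Big\|\leq(2M+\Delta+2)\,r_y\,.
\end{equation}
Isolating one term of this sum gives, for $x\sim y$,
\begin{equation}
\label{eq-prop}
\max\{r_z\,;\,\dist(z,y)\leq1,\ z\neq x\}\geq r_x/K\,.
\end{equation}

\noindent A vertex $x$ is called {\em heavy} if $r_x\geq\rho$ and {\em light} otherwise. A {\em cluster} is a connected component of the set of heavy vertices. If $y$ is heavy, a vertex $z$ realizing the maximum in (\ref{eq-prop}) satisfies $r_z\geq r_y$, so it belongs to the cluster of $y$.

\vspace{.1cm}

\noindent The next lemma uses the fact that $H$ commutes with the indicator of a half-tree up to finite rank. Commutators of this kind are familiar from Linnell's work on free groups \cite{Li93}.

\begin{lemma}
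\label{lem-clu}
Every cluster $C$ is finite. Let $\ell_C=(\sum_{x\in C}r_x^2)^{1/2}$. There is a unit vector $\phi_C\in\ell^2(C)$, with $|\phi_C(x)|=r_x/\ell_C$ and canonically defined up to a global sign, such that $w_C=P\phi_C$ satisfies
$$\|w_C\|\geq\ell_C/2\,,\hspace{1.5cm}\|v_x-\phi_C(x)w_C\|\leq K\rho\,,\quad x\in C\,.$$
\end{lemma}

\begin{pf}
Let $x\sim y$ and let $\chi$ be the indicator of the vertices closer to $y$ than to $x$. Then
$$a_{xy}\,(v_xv_y^\ast-v_yv_x^\ast)=P[H,\chi]P=P\,[H-E,\chi-\tfrac12]\,P\,.$$
The right side has norm at most $\epsilon$. The left side has norm $a_{xy}r_xr_y\sin\vartheta$, where $\vartheta$ is the angle between $v_x$ and $v_y$. If both vertices are heavy, this gives $\sin\vartheta\leq\rho^3/a_0<1$.

\vspace{.1cm}

\noindent As $C$ is a tree, there are signs $s_x$, unique up to a global one, such that the unit vectors $u_x=s_xv_x/r_x$ have positive inner product along each edge of $C$. Along these edges $\|u_x-u_y\|\leq2\rho^3/a_0$. Suppose that $|C|>2\rho^{-2}$, and choose a connected $D\subset C$ with $2\rho^{-2}<|D|\leq3\rho^{-2}$. For $x,y\in D$ one has $\|u_x-u_y\|\leq6\rho/a_0\leq1/2$, hence $\langle u_x,u_y\rangle\geq7/8$. Since $u_x$ lies in the range of $P$,
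$$1=\sum_{y\in T}\langle u_x,v_y\rangle^2\geq(7/8)^2\rho^2|D|>1\,.$$
This contradiction shows that $|C|\leq2\rho^{-2}$. Consequently $\|u_x-u_y\|\leq4\rho/a_0$ for all $x,y\in C$.

\vspace{.1cm}

\noindent Set $\phi_C(x)=s_xr_x/\ell_C$. Then $w_C=\ell_C\bar u$, where $\bar u=\ell_C^{-2}\sum_{x\in C}r_x^2u_x$ is a convex combination of the $u_x$. Thus $\|u_x-\bar u\|\leq4\rho/a_0\leq\min\{1/3,K\rho\}$. Both claims follow, because $v_x-\phi_C(x)w_C=s_xr_x(u_x-\bar u)$.
\end{pf}

\begin{lemma}
\label{lem-thin}
In the nonresonant case, every thin subtree $D$ satisfies
$$\max_{x\in D}r_x\leq K\max\{r_y\,;\,\dist(y,D)=1\}\,.$$
In particular, $r_x\leq K\rho$ on every thin cluster.
\end{lemma}

\begin{pf}
Consider $(v_x)_{x\in D}$ as an element of $\ell^2(D)\otimes\ell^2(T)$, of norm $\ell$, and apply $(H_D-E)\otimes1$ to it. The image has norm at least $\gamma\ell$. By (\ref{eq-eig}) this norm is at most $\epsilon\ell+|\partial D|\max_{\dist(y,D)=1}r_y$. It remains to use $\epsilon\leq\gamma/2$ and $|\partial D|\leq\Delta$.
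\end{pf}

\noindent From now on, $\Cc$ denotes the family of all clusters in the regular case, and the family of all clusters that are not thin in the nonresonant case.

\subsection{The Boundary of a Cluster}

\noindent The vector $\phi_C$ may be very small at the boundary of $C$. In a fractional moment, this is compensated by the number of boundary edges. An edge of $\partial C$ is written $xy$ with $x\in C$.

\begin{lemma}
\label{lem-bdy}
There is $t_0=t_0(\Delta,h)\in(0,1]$ such that, with $t=t_0/\log K$,
$$\sum_{xy\in\partial C}|a_{xy}\phi_C(x)|^t\geq\Delta\,,\hspace{1.5cm}C\in\Cc\,.$$
\end{lemma}

\begin{pf}
In the regular case, equality holds if $C$ is a single vertex. Such clusters are excluded from the rest of the proof. Let $m=\max_{x\in C}r_x$ and $c=\min\{1,h/2\}$. For $0<u\leq1$ let
$$S(u)=\{x\in C\,;\,r_x\geq um\}\,,\quad n(u)=|S(u)|\,,\quad b(u)=|\{xy\in\partial C\,;\,x\in S(u)\}|\,.$$
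For a finite set $S$ with $k\geq1$ connected components, set $q(S)=|\partial S|-2(k-1)$.

\vspace{.1cm}

\noindent (i) {\em For each $u$ there is a set $S$ with $S(u)\subset S\subset S(u/K)$ and $q(S)\geq\max\{\Delta+1,c|S|\}$.}

In the regular case take $S=S(u/K)$. A vertex $x\in C$ with $r_x=m$ has a neighbor $y\in C$, so (\ref{eq-prop}) shows that $|S|\geq2$. The claim follows from the identity $q(S)=(d-2)|S|+2$.

In the nonresonant case let $S$ be the union of the components $D$ of $S(u/K)$ that meet $S(u)$. None of them is thin. This is clear if $D=C$. If $D\neq C$, some vertex of $C$ lies outside $S(u/K)$, so that $um/K>\rho$. Then every vertex $y$ at distance one from $D$, heavy or light, has $r_y<um/K$. Since $\max_Dr\geq um$, Lemma~\ref{lem-thin} shows that $D$ is not thin. Hence $|\partial D|\geq\Delta+1\geq4$, and $|\partial D|-2\geq|\partial D|/2\geq c|D|$. The claim follows from $q(S)=2+\sum_D(|\partial D|-2)$.

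\vspace{.1cm}

\noindent (ii) Call an edge of $\partial S$ {\em loose} if its outer endpoint has only one neighbor in $S$. The other edges of $\partial S$, say $e$ of them, form a forest on the $k$ components of $S$ and on $j\leq e/2$ outer vertices. Thus $e\leq k+j-1$, which gives $e\leq2(k-1)$. So there are at least $q(S)$ loose edges.

At most $b(u/K)$ loose edges leave $C$. If $xy$ is loose, with $x\in S$ and $y\in C$, then (\ref{eq-prop}) provides $z\in S(u/K^2)$ with $z\neq x$ and $\dist(z,y)\leq1$. Since the edge is loose, $z\notin S$. A given $z$ arises from at most $\Delta+1$ vertices $y$, and $y$ determines the edge. Therefore
\begin{equation}
\label{eq-level}
\max\{\Delta+1,c\,n(u)\}\leq b(u/K)+(\Delta+1)\big(n(u/K^2)-n(u)\big)\,.
\end{equation}

\vspace{.1cm}

\noindent (iii) Since $K\geq8$, one has $t\leq t_0\leq1$. Set
$$F=\sum_{x\in C}(r_x/m)^t\,,\qquad B=\sum_{xy\in\partial C}(r_x/m)^t\,,\qquad X=\max\{\Delta+1,cF\}\,.$$
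Integrate (\ref{eq-level}) against the probability measure $t\,u^{t-1}du$ on $(0,1]$. The integral of $n(u)$ is $F$. Those of $n(u/K^2)$ and $b(u/K)$ are at most $K^{2t}F$ and $K^tB$. As $K^t=e^{t_0}$ and $F\leq X/c$, this gives
$$e^{t_0}B\geq(1-\zeta)X\,,\hspace{1.5cm}\zeta=(\Delta+1)(e^{2t_0}-1)/c\,.$$
Moreover $(\ell_C/m)^2\leq F\leq X/c$ and $a_0^t\geq K^{-t}=e^{-t_0}$. If $\zeta<1$, the sum in the statement is thus at least
$$e^{-t_0}B\,(X/c)^{-t/2}\geq e^{-2t_0}(1-\zeta)\,c^{t_0/2}\,(\Delta+1)^{1-t_0/2}\,.$$
The right side depends only on $t_0,\Delta,h$ and tends to $\Delta+1$ as $t_0\to0$.
\end{pf}

\subsection{Small Singular Values on a Forest}

\noindent Let $Y$ be the set of light vertices. Let $\Phi:\ell^2(\Cc)\to\ell^2(T)$ be the isometry $\Phi\delta_C=\phi_C$, and let $R=1_YH\Phi:\ell^2(\Cc)\to\ell^2(Y)$. A light vertex $y$ has at most one neighbor $x$ in a given cluster $C$. If it has one then $R_{yC}=a_{xy}\phi_C(x)$, and otherwise $R_{yC}=0$. The nonzero entries of $R$ are the edges of a locally finite bipartite forest on $\Cc\cup Y$. Each row has at most $\Delta$ of them and, by Lemma~\ref{lem-bdy},
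\begin{equation}
\label{eq-R}
|R_{yC}|\leq1\,,\hspace{1.5cm}\sum_{y}|R_{yC}|^t\geq\Delta\,.
\end{equation}

\noindent For a function $f$ on $\Cc$, let $\Av f(C)$ be the expectation of $f(C_o)/|C_o|$ on the event that the root lies in some $C_o\in\Cc$. This is an integral against a measure of mass at most one. Spreading mass uniformly over each cluster, [T3] gives
\begin{equation}
\label{eq-mtp}
\EM\sum_{C\in\Cc}f(o,C)=\Av\sum_{z\in T}f(z,C)
\end{equation}
for nonnegative invariant $f$, and also for signed $f$ under absolute convergence. All the functions to which this is applied are independent of the signs of the $\phi_C$.

\begin{lemma}
\label{lem-sing}
For $0<\eta\leq1$ let $\mu_C=\langle\delta_C,\eta^2(\eta^2+R^\ast R)^{-1}\delta_C\rangle$. Then $\Av\mu_C\leq\eta^{t/2}$.
\end{lemma}

\begin{pf}
The starting point is the monomer-dimer recursion \cite{HL72}, in the resolvent form used in \cite{BLS11}. Let $J=R+R^\ast$ on $\ell^2(\Cc\cup Y)$. For a node $j$ of the forest let $\mu_j=\langle\delta_j,\eta^2(\eta^2+J^2)^{-1}\delta_j\rangle\in(0,1]$. For an edge $jk$ let $\mu_{j\to k}$ be the same quantity after deleting this edge. Since the forest is bipartite, the diagonal entries of $(J-\imath\eta)^{-1}$ are $\imath\mu_j/\eta$. The Schur complement formula therefore reads
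$$\frac1{\mu_j}=1+\sum_{k\sim j}\frac{J_{jk}^2}{\eta^2}\,\mu_{k\to j}\,,
\hspace{1.2cm}
\frac1{\mu_j}=\frac1{\mu_{j\to k}}+\frac{J_{jk}^2}{\eta^2}\,\mu_{k\to j}\,.$$
With $z=\eta^{-2}J_{jk}^2\,\mu_{j\to k}\,\mu_{k\to j}$, the second identity says $\mu_j=\mu_{j\to k}/(1+z)$. Hence the symmetric quantity $g_{jk}=z/(1+z)\geq0$ satisfies
\begin{equation}
\label{eq-dimer}
\mu_j+\sum_{k\sim j}g_{jk}=1\,,\hspace{1.5cm}J_{jk}^2\,\mu_j\,\mu_k=\eta^2g_{jk}(1-g_{jk})\,.
\end{equation}
Set $g_{yC}=0$ if $R_{yC}=0$, and define
$$X_{yC}=(R_{yC}^2\,\mu_C)^{t/2}\,,\hspace{1.5cm}f(y,C)=\Big(\frac1\Delta-g_{yC}\Big)X_{yC}\,.$$
Along a column, (\ref{eq-R}) and (\ref{eq-dimer}) give
\begin{equation}
\label{eq-col}
\sum_yf(y,C)\geq\mu_C^{t/2}-\mu_C^{t/2}(1-\mu_C)=\mu_C^{1+t/2}\,.
\end{equation}
Along a row, $X_{yC}=\big(\eta^2g_{yC}(1-g_{yC})/\mu_y\big)^{t/2}$. If $g\geq g'$ are two entries of this row, then $g+g'\leq1$, and so $g(1-g)\geq g'(1-g')$. Thus the lists $(g_{yC})$ and $(X_{yC})$, indexed by the neighbors of $y$ and padded with zeros to length $\Delta$, are similarly ordered. Chebyshev's sum inequality gives $\sum_Cg_{yC}X_{yC}\geq\Delta^{-1}(1-\mu_y)\sum_CX_{yC}$, that is,
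\begin{equation}
\label{eq-row}
\sum_Cf(y,C)\leq\frac{\mu_y}\Delta\sum_CX_{yC}\leq\mu_y^{1-t/2}\eta^t\leq\eta^t\,.
\end{equation}
Extend $f$ by zero to heavy vertices. Since $\sum_C|f(o,C)|\leq\Delta$, eq.~(\ref{eq-mtp}) applies, and (\ref{eq-col}), (\ref{eq-row}) give $\Av\mu_C^{1+t/2}\leq\eta^t$. By H\"older's inequality, $\Av\mu_C\leq\eta^{t/(1+t/2)}\leq\eta^{t/2}$.
\end{pf}

\subsection{Proof of Theorems~\ref{th-hold} and~\ref{th-gen}}

\noindent By Lemma~\ref{lem-thin}, $r_x\leq K\rho$ at every vertex outside the clusters of $\Cc$. Together with Lemma~\ref{lem-clu} and (\ref{eq-mtp}), this gives
\begin{equation}
\label{eq-mass}
\EM\,r_o^2\leq K^2\rho^2+\Av\ell_C^2\leq K^2\rho^2+4\Av\|w_C\|^2\,.
\end{equation}
Let $y$ be light. The sum in (\ref{eq-star}) has norm at most $K\rho$. Replace $v_x$ in it by $\phi_C(x)w_C$ if $x\in C\in\Cc$, and by $0$ otherwise. Each replacement costs at most $K\rho$, so that
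\begin{equation}
\label{eq-constr}
\Big\|\sum_CR_{yC}\,w_C\Big\|\leq(\Delta+1)K\rho\,.
\end{equation}

\noindent Let $Z=\eta(\eta^2+R^\ast R)^{-1/2}$. The inequality $1\leq(1+s)^{-1}+s$, for $s\geq0$, implies $\|\xi\|^2\leq\|Z\xi\|^2+\eta^{-2}\|R\xi\|^2$ for all $\xi\in\ell^2(\Cc)$. Take $\xi=\Phi^\ast P\delta_o$, whose coordinates are the numbers $w_C(o)$. Mass transport evaluates the expectations of the three terms:
\begin{align*}
\EM\|\xi\|^2&=\EM\sum_Cw_C(o)^2=\Av\|w_C\|^2\,,\\
\EM\|Z\xi\|^2&=\EM\sum_C(P\Phi Z\delta_C)(o)^2=\Av\|P\Phi Z\delta_C\|^2\leq\Av\mu_C\,,\\
\EM\|R\xi\|^2&=\EM\sum_{y\in Y}\Big(\sum_CR_{yC}w_C(o)\Big)^2
=\EM\,1_Y(o)\Big\|\sum_CR_{oC}w_C\Big\|^2\,.
\end{align*}
Choose $\eta=\rho^{1/2}$. Then Lemma~\ref{lem-sing}, (\ref{eq-mass}) and (\ref{eq-constr}) yield
$$N([E-\epsilon,E+\epsilon])\leq K^2\rho^2+4\rho^{t/4}+4(\Delta+1)^2K^2\rho\leq C\,\epsilon^{t/20}\,.$$
Since $t=t_0/\log K$, this is Theorem~\ref{th-gen}. In the regular case $E$ is arbitrary and $K=2M+2d+2$, which gives Theorem~\ref{th-hold}.
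\hfill$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Prescribing the Density of States}

\noindent The construction has two parts. First, an energy with law $\nu$ is attached to each vertex, in such a way that small differences do not accumulate on any subtree. Then a potential is found which has exactly these energies as eigenvalues.

\subsection{Separated Energies}

\begin{defini}
Let $L\geq1$. A map $e:\TM_d\to[0,1]$ is called $L$-separated if, for every finite subtree $\tau$ and every $x\in\tau$,
$$\prod_{y\in\tau\setminus\{x\}}|e_x-e_y|\geq L^{-(|\tau|-1)}\,.$$
\end{defini}

\noindent Such maps are injective, and they form a compact subset of $[0,1]^{\TM_d}$. They will be produced with the following form of the Lov\'asz local lemma.

\begin{proposi}[Moser and Tardos {\cite[Theorem 1.2]{MT10}}]
\label{prop-mt}
Consider finitely many events $B$, each determined by a finite subset of a family of independent random variables. Assume that there are numbers $p_B\in(0,1)$ with $\PM(B)\leq p_B\prod(1-p_{B'})$, the product running over the events $B'\neq B$ that share a variable with $B$. As long as some event occurs, pick an occurring one arbitrarily and resample its variables. Then the expected number of times $B$ is resampled is at most $p_B/(1-p_B)$.
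\end{proposi}

\begin{lemma}
\label{lem-sep}
Let $\nu$ and $L$ be as in Theorem~\ref{th-inv}. There is a random $L$-separated map $e$, whose law is invariant and ergodic under the automorphisms of $\TM_d$, such that $e_o$ has law $\nu$.
\end{lemma}

\begin{pf}
Let $|\cdot|_\circ$ be the distance to $0$ in $\RM/\ZM$, and let $\Lambda=10^4d^4$. For a subtree $\tau$ with $n\geq1$ edges, let $B_\tau$ be the set of $\omega\in(\RM/\ZM)^{\TM_d}$ such that $\prod_{y\in\tau\setminus\{x\}}|\omega_x-\omega_y|_\circ<\Lambda^{-n}$ for some $x\in\tau$. If the $\omega_x$ are independent and uniform, Markov's inequality and $\int_0^1|u|_\circ^{-1/2}du<3$ give
$$\PM(B_\tau)\leq(n+1)(3\Lambda^{-1/2})^n\leq(16d^2)^{-n}\,.$$
Set $p_\tau=(8d^2)^{-n}$. A subtree with $n$ edges containing $x$ is the range of a walk of length $2n$ starting at $x$. Hence $\sum_{\tau\ni x}p_\tau\leq\sum_{n\geq1}8^{-n}=1/7$, and
$$\prod_{\tau'\cap\tau\neq\emptyset}(1-p_{\tau'})\geq(6/7)^{n+1}\geq2^{-n}\,.$$
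So Proposition~\ref{prop-mt} applies to every finite subfamily of the $B_\tau$.

\vspace{.1cm}

\noindent The resampling is now performed equivariantly. Let $U_{x,k}$, for $x\in\TM_d$ and $k\geq0$, be independent and uniform on $\RM/\ZM$, and start from $\omega_x=U_{x,0}$. In round $k\geq1$, mark each $\tau$ with probability $p_\tau$, independently of everything else. Call $\tau$ {\em selected} if it is marked and meets no other marked subtree. For each selected $\tau$ such that $B_\tau$ currently occurs, replace $\omega_x$ by $U_{x,k}$ for all $x\in\tau$.

\vspace{.1cm}

\noindent The subtrees selected in one round are disjoint. If only those inside a fixed ball are allowed to be resampled, the process is a run of the algorithm of Proposition~\ref{prop-mt}. Given the selections, the history of $\tau$ during the first $k$ rounds depends on finitely many subtrees, so it is not affected by this restriction when the ball is large. By Fatou's lemma, the expected total number of resamplings of $\tau$ is at most $p_\tau/(1-p_\tau)$. This is summable over $\tau\ni x$. Hence each $\omega_x$ is eventually constant, almost surely. Every $\tau$ is selected infinitely often and resampled finitely often, so the limit $\omega$ lies in no $B_\tau$.

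\vspace{.1cm}

\noindent The limit is an equivariant function of independent variables, on whose index set the automorphisms act with infinite orbits. Its law is therefore invariant and ergodic. Adding a constant to all the $U_{x,k}$ adds the same constant to $\omega$, so $\omega_o$ is uniform.

\vspace{.1cm}

\noindent Finally represent $\omega_x$ in $(0,1)$ and set $e_x=\min\{E\,;\,\nu([0,E])\geq\omega_x\}$. Then $e_o$ has law $\nu$. Since $\nu$ has no atoms, $\nu([0,e_x])=\omega_x$, and thus $|\omega_x-\omega_y|_\circ\leq C_0|e_x-e_y|^\beta$. It follows that $e$ is $(\Lambda C_0)^{1/\beta}$-separated.
\end{pf}

\subsection{From Eigenvalues to Potentials}

\noindent Let $e$ be $L$-separated. Set $\theta=(4dL)^{-1}$ and $\kappa_0=\theta/(4L)=(16dL^2)^{-1}$.

\begin{defini}
Let $W\subset\TM_d$ be a subtree and let $0\leq\kappa\leq\kappa_0$. A bounded potential $V$ on $W$ is called a solution for $(W,\kappa)$ if $\ell^2(W)$ has an orthonormal basis $(\psi_x)_{x\in W}$ with
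$$(\kappa A_W+V)\psi_x=e_x\psi_x\,,\hspace{1.5cm}|\psi_x(y)|\leq\theta^{\dist(x,y)}\,.$$
\end{defini}

\noindent For a solution, $V(y)=\sum_xe_x\psi_x(y)^2\in[0,1]$. Moreover $d\theta^2\leq1/48$, so that
\begin{equation}
\label{eq-dom}
\sum_{y\neq x}\theta^{2\dist(x,y)}\leq\frac1{47}\,,\hspace{1.5cm}\psi_x(x)^2\geq\frac{46}{47}\,.
\end{equation}
The decay of the eigenvectors improves itself.

\begin{lemma}
\label{lem-boot}
If $W$ is finite, the eigenvectors of any solution satisfy $|\psi_x(y)|\leq(\theta/2)^{\dist(x,y)}$.
\end{lemma}

\begin{pf}
Let $H=\kappa A_W+V$ and $G=(z-H)^{-1}$. Let $\Pi$ be the path from $x$ to $y$, of length $n\geq1$. As it is the only path between these vertices, Cramer's rule and Jacobi's identity for complementary minors give
$$G(x,y)=\kappa^n\,\frac{\det(z-H_{W\setminus\Pi})}{\det(z-H)}=\kappa^n\det\big(G(p,p')\big)_{p,p'\in\Pi}\,.$$
Insert $G(p,p')=\sum_k\psi_k(p)\psi_k(p')/(z-e_k)$ on both sides and expand the last determinant by the Cauchy--Binet formula. The residue at $z=e_x$ is
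\begin{equation}
\label{eq-cb}
\psi_x(x)\,\psi_x(y)=\kappa^n\sum_{S\ni x,\ |S|=n+1}D_S^2\prod_{k\in S\setminus\{x\}}\frac1{e_x-e_k}\,,
\end{equation}
where $D_S=\det(\psi_k(p))_{p\in\Pi,\,k\in S}$. No divisor is repeated in a term of this sum.

\vspace{.1cm}

\noindent For a map $\pi:\Pi\to W$ let $|\pi|=\sum_{p\in\Pi}\dist(p,\pi(p))$. As $D_S$ is a minor of an orthogonal matrix, $D_S^2\leq|D_S|\leq\sum_\pi\theta^{|\pi|}$, the sum running over the bijections $\pi:\Pi\to S$. For each such $\pi$, the union of $\Pi$ with the paths from $p$ to $\pi(p)$ is a subtree which contains $S$ and has at most $n+|\pi|$ edges. Since $e$ is $L$-separated and all $|e_x-e_k|\leq1$, the product in (\ref{eq-cb}) is at most $L^{n+|\pi|}$ in modulus. Summing over all maps $\pi:\Pi\to W$,
$$|\psi_x(x)\psi_x(y)|\leq(\kappa L)^n\prod_{p\in\Pi}\ \sum_{k\in W}(L\theta)^{\dist(p,k)}\leq(\kappa L)^n\,(4/3)^{n+1}\,.$$
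By (\ref{eq-dom}), $|\psi_x(y)|\leq(2\kappa L)^n\leq(\theta/2)^n$.
\end{pf}

\begin{lemma}
\label{lem-sol}
For $0\leq\kappa\leq\kappa_0$ there is exactly one solution $V$ for $(\TM_d,\kappa)$. The map $e\mapsto V$ is continuous for the product topology and commutes with the automorphisms of $\TM_d$.
\end{lemma}

\begin{pf}
(i) Let $W$ be finite, and consider the set of $\kappa\in[0,\kappa_0]$ for which a solution exists. It contains $0$, with $V=e$, and it is closed by compactness. At a solution the eigenvalues are simple, so eigenvalues and eigenvectors are smooth functions of $(\kappa,V)$ nearby. The Jacobian matrix of the eigenvalues with respect to $V$ is $(\psi_x(y)^2)_{x,y}$. By (\ref{eq-dom}) it is strictly diagonally dominant, hence invertible. The implicit function theorem gives, for nearby $\kappa$, a nearby potential with the same eigenvalues. By Lemma~\ref{lem-boot} and continuity, this potential is again a solution. So the set is also open, and it equals $[0,\kappa_0]$.

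\vspace{.1cm}

\noindent (ii) Let $W$ increase to $\TM_d$. Along a subsequence all the numbers $V(y)$ and $\psi_x(y)$ converge. The eigenvalue equations and the decay bounds pass to the limit. Since $d\theta<1$, so do the relations $\sum_y\psi_x(y)\psi_{x'}(y)=\delta_{xx'}$ and $\sum_x\psi_x(y)\psi_x(y')=\delta_{yy'}$, by dominated convergence. Hence the limit is a solution.

\vspace{.1cm}

\noindent (iii) Let $V,V'$ be two solutions, with eigenvectors $\psi_x,\psi'_x$. As these have the same eigenvalue, $\langle\psi_x,(V-V')\psi'_x\rangle=0$. By (\ref{eq-dom}), this gives $46\,|V(x)-V'(x)|\leq\|V-V'\|_\infty$ for all $x$, so that $V=V'$. Uniqueness implies equivariance. The limiting argument of (ii) shows that $e\mapsto V$ has a closed graph, and continuity follows by compactness.
\end{pf}

\subsection{Proof of Theorem~\ref{th-inv}}

\noindent Let $e$ be given by Lemma~\ref{lem-sep} and $V$ by Lemma~\ref{lem-sol}. The law of $V$ is invariant and ergodic, and the eigenvectors have the required decay. The numbers $\psi_x(y)^2=\langle\delta_y,1_{\{e_x\}}(\kappa A+V)\delta_y\rangle$ are measurable equivariant functions of $e$. Hence, by mass transport,
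$$N(I)=\EM\sum_x1_I(e_x)\,\psi_x(o)^2=\EM\,1_I(e_o)\sum_y\psi_o(y)^2=\nu(I)\,.$$
\hfill$\Box$

\subsection{Proof of Theorems~\ref{th-char} and~\ref{th-spec}}

\noindent In Theorem~\ref{th-char}, (i) implies (ii) by Theorem~\ref{th-hold} applied to $A+V/\kappa$. After an affine change of the energy, (ii) implies (iii) by Theorem~\ref{th-inv}. Clearly (iii) implies (i).

\vspace{.1cm}

\noindent For an ergodic potential the spectrum is almost surely $\supp N$. Indeed, if an open interval $U$ has $N(U)=0$, then $1_U(H)=0$ almost surely by [T3]. If $N(U)>0$, then $U$ meets the spectrum with positive probability, hence almost surely. By Theorem~\ref{th-char}, the spectra in Theorem~\ref{th-spec}(i) are thus exactly the compact supports of H\"older probability measures.

\vspace{.1cm}

\noindent A set charged by an $\alpha$-H\"older measure has Hausdorff dimension at least $\alpha$, so the stated condition is necessary. Conversely, let $0<\beta<\inf_U\dim_H(\Sigma\cap U)$. For each interval $U$ with rational endpoints meeting $\Sigma$, Frostman's lemma gives a $\beta$-H\"older probability measure on $\Sigma\cap U$. A convex combination of these measures, with positive weights decreasing fast enough, is $\beta$-H\"older and has support $\Sigma$.

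\vspace{.1cm}

\noindent The lower bound in Theorem~\ref{th-spec}(ii) is Theorem~\ref{th-hold}. Since $\alpha_d(M)\leq1$, the upper bound need only be proved for large $M$. Define $\beta\in(0,1)$ by
$$M=16d\,(4\cdot10^4d^4)^{2/\beta}\,.$$
Let $\nu$ be the uniform measure on the self-similar Cantor set in $[0,1]$ with two branches of ratio $r=2^{-1/\beta}$. This set has dimension $\beta$. An interval with $r^{k+1}\leq|I|<r^k$ meets at most two intervals of generation $k$, so $\nu(I)\leq2^{1-k}\leq4|I|^\beta$. Theorem~\ref{th-inv} applies with $C_0=4$ and $\kappa=1/M$. The spectrum of the resulting operator $A+MV$ is a Cantor set of dimension $\beta$. Hence $\alpha_d(M)\leq\beta=O(1/\log M)$.
\hfill$\Box$

\vspace{.2cm}

\noindent It remains to show that Theorem~\ref{th-hold} does not extend to variable hopping. On $\TM_d$ the thin subtrees are the single vertices. For $V=0$, Theorem~\ref{th-gen} thus applies at every energy except $E=0$, and this exception is real.

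\begin{exam}[{\bf Variable hopping}]
\label{ex-hop}
{\em Let $n\geq2$. Consider the bipartite $d$-regular multigraph with vertices $x_j,y_j$, $j\in\ZM/2n\ZM$, in which $x_j$ is joined to $y_{j+1}$ by one edge and to $y_j$ by $d-1$ edges. Match $x_j$ with $y_{j+1}$ for $0\leq j<n$, and with $y_j$, along one edge, for $n<j<2n$. Only $x_n$ and $y_0$ are unmatched, and their distance is at least $n$. Give weight $1$ to the edges of the matching and weight $1/(2d)$ to the others. The lift to $\TM_d$, with $V=0$ and a uniform root, satisfies [T1-T3].

Write $H=H_0+H_1$, where $H_0$ comes from the matching. Then $Q=H_0^2$ is the projection onto the matched vertices and $\|H_1\|\leq1/2$. For $f$ supported on the lifts of $x_n$, let $\Psi f=\sum_{k\geq0}(-H_0H_1)^kf$. Since $H_0f=0$,
$$(1-Q)\Psi f=f\,,\hspace{1.5cm}H\Psi f=(1-Q)H_1\Psi f\,.$$
By bipartiteness the last vector is supported on the lifts of $y_0$, so only the terms with $2k+1\geq n$ contribute to it. Thus $\|H\Psi f\|\leq\epsilon_n\|f\|\leq\epsilon_n\|\Psi f\|$, with $\epsilon_n=2^{-(n-1)/2}$. The range of $\Psi$ is closed, has von Neumann dimension $1/(4n)$ (see \cite[Section 5]{AL07} for the trace), and meets the spectral subspace $\{|H|>\epsilon_n\}$ only in $0$. Hence
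$$N([-\epsilon_n,\epsilon_n])\geq\frac1{4n}\,.$$
If $n$ is chosen at random, with probability proportional to $n^{-2}$, the resulting stationary operator has weights in $\{1/(2d),1\}$ and its density of states is not H\"older at the origin.}
\hfill$\Box$
\end{exam}

\end{document}
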